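\documentclass{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dR}{\mathrm{dR}}

\title{Irreducibility of rigid functions on the Drinfeld tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any finite extension of $\Q_p$, and let $\rho$ be an irreducible smooth representation of the quaternion units over $F$ with $\dim\rho>1$. We prove that the $\rho$-part of the space of rigid functions on the Drinfeld tower is a topologically irreducible representation of $\GL_2(F)$. This was known for $F=\Q_p$ and for the first covering. More precisely, we find all closed subspaces which are stable under the Lie algebra $\mathfrak{sl}_2$.
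\end{abstract}

\maketitle

\section{Introduction}

This article concerns the representations of $G=\GL_2(F)$ on rigid analytic functions on the coverings of Drinfeld's half plane $\Omega=\PP^1\smallsetminus\PP^1(F)$. Here $F$ is a finite extension of $\Q_p$, with no condition on $p$ or on the ramification. Let $D$ be the quaternion division algebra over $F$, and $D^1\subset D^\times$ the kernel of the reduced norm. Drinfeld \cite{Dri76} constructed a tower of \'etale coverings of $\Omega$ with commuting actions of $G$ and $D^\times$.

Start with an absolutely irreducible smooth representation $\rho$ of $D^\times$ over a $p$-adic field $K$, and choose a covering $\MM$ in the tower whose level is deep enough for $\rho$. For $k\in\mathbb{Z}$ put
$$
\OO_k(\rho)=\big(H^0(\MM,\OO(k))\otimes_K\rho\big)^{D^\times},
$$
where $\OO(k)$ is pulled back from $\PP^1$. This is a Fr\'echet representation of $G$. The case $k=0$ is that of functions, and $k=-2$ is that of differential forms, up to a twist.

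If $\dim\rho=1$ these spaces are built from duals of principal series and finite-dimensional representations, by the work of Morita \cite{Mor84}. If $\dim\rho>1$ the dual of $\OO_0(\rho)$ is meant to be the main non-smooth constituent in the $p$-adic Langlands correspondence for supercuspidal parameters, and it is expected to be topologically irreducible.

For $F=\Q_p$ this is known. Dospinescu and Le Bras \cite{DLB17} described the dual through the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, and Colmez \cite{Col19} proved irreducibility using $(\varphi,\Gamma)$-modules. For general $F$, Ardakov and Wadsley \cite{AW23} proved admissibility and irreducibility for the first covering, following work of Patel, Schmidt and Strauch \cite{PSS19}. At higher levels Taylor \cite{Tay24} proved irreducibility of the underlying equivariant connection, and Qiu and Su \cite{QS25} proved admissibility by global methods. To our knowledge, irreducibility of $\OO_0(\rho)$ has remained open beyond the first covering whenever $F\neq\Q_p$.

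We settle this question, and in fact describe all closed subspaces stable under $\g=\mathfrak{sl}_2(K)$. Every $D^1$-stable subspace $\tau\subset\rho$ defines a vector bundle with connection $V_\tau$ on $\Omega$, and $V_\tau(\Omega)$ is a closed subspace of $V_\rho(\Omega)=\OO_k(\rho)$; see Section \ref{cover}.

\begin{thm}\label{main}
Let $\rho$ and $\rho'$ be absolutely irreducible smooth representations of $D^\times$ of dimension greater than one, and let $k\geq-1$.
\begin{itemize}
\item[(a)] The closed $\g$-stable subspaces of $\OO_k(\rho)$ are exactly the spaces $V_\tau(\Omega)$, where $\tau$ runs over the $D^1$-stable subspaces of $\rho$. These are also the closed subspaces stable under any given open subgroup of $\SL_2(F)$.
\item[(b)] $\OO_k(\rho)$ is a topologically irreducible representation of $\GL_2(F)$.
\item[(c)] The continuous $\g$-linear maps $\OO_k(\rho)\to\OO_k(\rho')$ are given by $\Hom_{D^1}(\rho,\rho')$, and the $G$-equivariant ones by $\Hom_{D^\times}(\rho,\rho')$.
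\end{itemize}
\end{thm}

By reflexivity the strong dual of $\OO_k(\rho)$ is topologically irreducible as well. Part (a) shows that the number of constituents does not grow as one restricts to smaller open subgroups of $\SL_2(F)$. This is in contrast with principal series. We have not seen (a) stated even for $F=\Q_p$. In Section \ref{forms} we deduce that the space of differential forms has length three and list all its closed subrepresentations.

The idea comes from the paper \cite{LS22} of Lahiri and Sorensen on rigid analytic principal series. They prove irreducibility by working directly with a closed invariant subspace. Limits of polynomials in a single torus operator, modelled on Hida's idempotent, extract an extreme weight vector, and this reduces the problem to a Verma module. The space $\OO_k(\rho)$ itself is not described by weight vectors. We show that any quotient by a closed submodule which generates the bundle is topologically generated by lowest weight vectors, attached to the points of $\PP^1(F)$. The method of \cite{LS22} then applies to this quotient. The proof has three steps.
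\begin{itemize}
\item The topology of $\OO_k(\rho)$ is defined by finitely generated modules over completions of $U(\g)$ (Section \ref{supp}). This is a form of the admissibility theorem of \cite{QS25}, and only its proof is new. We deduce it by a local argument from the computation of the de Rham cohomology of the tower in \cite{CDN20}.
\item The slope argument of \cite{LS22} shows that a nonzero quotient as above maps nontrivially to $\OO(\Omega)$ modulo polynomials, which is the dual of a principal series (Section \ref{verma}).
\item A Cauchy transform turns such a map into a horizontal section near the boundary of $\Omega$, and there is none (Section \ref{cauchy}).
\end{itemize}

Several other ideas are borrowed. Recovering multiplication by the coordinate $z$ from the relation $\partial z=z\partial+1$ is a device of \cite{DLB17}, and the proof of part (c) is essentially theirs. Our lowest weight vectors are a concrete form of the localization of Beilinson and Bernstein, developed in this setting by Ardakov \cite{Ard21}. Weight arguments in completed Verma modules go back to F\'eaux de Lacroix \cite{Fea99}; see also \cite{Sch13}. Section \ref{supp} uses Jacquet's averaging lemma, the Taylor projector onto horizontal sections, and the compactness argument of Cartan, Serre and Kiehl. We prove nothing about the towers for $\GL_d$ with $d>2$.

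\section{Notation}

Let $\OO_F$ be the valuation ring of $F$ and $\varpi$ a uniformizer. The field $K$ is a finite extension of the completed maximal unramified extension of $F$. It is taken large enough for the representations and connected components below to be defined over it. Since $K$ is discretely valued, the Hahn--Banach theorem holds. All rigid spaces are over $K$. We put
$$
H=\SL_2(\OO_F),\qquad n_b=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad t=\begin{pmatrix}\varpi&0\\0&\varpi^{-1}\end{pmatrix}.
$$
These act on the coordinate $z$ of $\PP^1$ by M\"obius transformations, so $n_b$ is translation by $b$ and $t$ is multiplication by $\varpi^2$. We write $\partial=d/dz$.

For $m\geq1$ the $H$-translates of the disc $\{|z|<|\varpi|^m\}$ are finitely many disjoint open discs which cover $\PP^1(F)$. We call them the \emph{holes} of their complement $\Omega_m$. The affinoids $\Omega_m$ form a Stein covering of $\Omega$. On $\Omega_m$ we have
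\begin{equation}\label{dist}
|z|\leq|\varpi|^{-m}\qquad\text{and}\qquad|z-a|\geq|\varpi|^m\quad\text{for all }a\in F.
\end{equation}
A nonempty affinoid $X\subset\Omega$ is \emph{standard} if it is the complement of finitely many open discs, each of which meets $\PP^1(F)$. Let $R$ be the ring of rational functions with poles in $\PP^1(F)$. By Mittag-Leffler decomposition, $R$ is dense in $\OO(X)$ for standard $X$; see \cite[Ch.~2]{FP04}. Let $P_k$ be the space of polynomials of degree at most $k$, with $P_{-1}=0$.

Let $e,h,f$ be the usual basis of $\g$. For $n\geq1$ let $\UU_n$ be the completion of $U(\g)$ with orthonormal basis $(\varpi^ne)^i(\varpi^nh)^j(\varpi^nf)^l$. It is a Noetherian Banach algebra \cite{AW13}, on which $H$ acts isometrically by $\Ad$. A finitely generated $\UU_n$-module has a canonical Banach topology, and all its submodules are closed \cite[Prop.~2.1]{ST03}.

\begin{defn}
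A Fr\'echet $\g$-module $M$ is of \emph{finite type} if the following holds for every continuous seminorm $q$ and all sufficiently large $n$. There is a continuous $\g$-linear map with dense image from $M$ to a finitely generated $\UU_n$-module $M_n$, such that $q$ is dominated by the norm of $M_n$.
\end{defn}

\begin{lem}\label{stable}
If $M$ is of finite type, so are its closed submodules, the corresponding quotients, and $M\otimes P$ for any finite-dimensional algebraic representation $P$ of $\SL_2$.
\end{lem}

\begin{proof}
For a closed submodule $W$ let $W_n$ be the closure of its image in $M_n$. This is a $\UU_n$-submodule, and we use $W_n$ for $W$ and $M_n/W_n$ for $M/W$. For the last claim we use the Banach $\UU_n$-module $M_n\otimes P$. If $x_1,\ldots,x_s$ generate $M_n$, the subspaces $x_i\otimes P$ generate a submodule which contains each $U(\g)x_i\otimes P$. It is therefore dense. It is also closed: $M_n\otimes P$ is finitely generated, being an iterated extension of copies of $M_n$ after passing to the graded modules, on which $\varpi^n\g$ acts trivially through $P$.
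\end{proof}

\section{Drinfeld coverings}\label{cover}

We recall the facts we need about the tower; see \cite{Dri76}, \cite{DLB17}, \cite{CDN20}, and \cite{Str08} for the connected components. Let $D_\ell\subset\OO_D^\times$ be a principal congruence subgroup acting trivially on $\rho$. The corresponding covering $\MM\to\Omega$ is Galois with group $D^\times/D_\ell$, and carries a commuting continuous action of $G$. Its geometric connected components form a torsor under $F^\times/\mathrm{Nrd}(D_\ell)$. The groups $G$ and $D^\times$ act on this torsor through the determinant and the reduced norm.

Fix a component $Y$. Then $Y\to\Omega$ is a finite \'etale Galois covering with group $\Delta=D^1/(D^1\cap D_\ell)$, and $\SL_2(F)$ acts on $Y$. For a finite-dimensional representation $\tau$ of $\Delta$ let $V_\tau$ be the vector bundle on $\Omega$ with sections $(\OO_Y\otimes\tau)^\Delta$. The derivation $\partial$ lifts to $Y$ and makes $V_\tau$ an $\SL_2(F)$-equivariant connection. For an affinoid $X\subset\Omega$ we write $\|\cdot\|_X$ for the supremum norm on $V_\tau(X)$, taken over the preimage of $X$ in $Y$.

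Trivialize $\OO(k)$ over $\Omega$ in the usual way. This gives the \emph{weight $k$} action of $\SL_2(F)$ on $V_\tau(\Omega)$, and the action
\begin{equation}\label{lie}
e=-\partial,\qquad h=k-2z\partial,\qquad f=z^2\partial-kz
\end{equation}
of $\g$. We write $V_\tau(\Omega)_k$ when the weight matters. The action of $n_b$ is the same in all weights.

For each $m$ and all small enough $b$, the element $n_b$ acts on $V_\tau(\Omega_m)$ by the series $\exp(be)$. Indeed both come from lifts to $Y$ of one translation. They differ by a deck transformation, which is trivial for small $b$ by continuity. It follows that a closed subspace stable under an open subgroup of $\SL_2(F)$ is stable under $e$ and $f$, hence under $\g$.

Restriction to $Y$ identifies $\OO_k(\rho)$ with $V_\rho(\Omega)_k$. Given $g\in G$, choose $d\in D^\times$ such that $(g,d)$ stabilizes $Y$. Then
\begin{equation}\label{perm}
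g\text{ acts on }V_\rho(\Omega)=(\OO(Y)\otimes\rho)^\Delta\text{ by }(g,d)\otimes\rho(d),\quad\text{so}\quad gV_\tau(\Omega)=V_{\rho(d)\tau}(\Omega).
\end{equation}
Every $d\in D^\times$ arises from some $g$.

From now on $\rho$ is absolutely irreducible and $\dim\rho>1$. Then $\rho^\Delta=0$, because $D^1$ is normal in $D^\times$ with abelian quotient.

\begin{lem}\label{conn}
Let $\tau$ and $\tau'$ be representations of $\Delta$.
\begin{itemize}
\item[(a)] The horizontal sections of $V_\tau$ on $\Omega$ are $\tau^\Delta$. Every $\partial$-stable coherent subsheaf of $V_\tau$ comes from a subrepresentation of $\tau$.
\item[(b)] Suppose $\tau^\Delta=0$, and let $B$ be an $\SL_2(F)$-translate of the closed unit disc. Then $V_\tau$ has no nonzero horizontal section on $B\cap\Omega$.
\item[(c)] Let $U\subset\Omega$ be an admissible open. A continuous map $V_\tau(\Omega)\to V_{\tau'}(U)$ which commutes with $z$ and $\partial$ comes from a horizontal morphism $V_\tau|_U\to V_{\tau'}|_U$.
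\end{itemize}
\end{lem}

\begin{proof}
(a) The first claim holds because $Y$ is geometrically connected. A $\partial$-stable coherent subsheaf is a subbundle. Its pullback to $Y$ defines a map from $Y$ to a Grassmannian of $\tau$ with zero derivative. This map is constant, and its value is $\Delta$-stable.

(b) By equivariance we may take $B=\{|z|\leq1\}$. The connected opens $t^{-i}B\cap\Omega$ exhaust $\Omega$, and by equivariance their spaces of horizontal sections all have the same finite dimension. The restriction maps between these spaces are injective, hence bijective. So a horizontal section on $B\cap\Omega$ extends to $\Omega$, and we apply (a).

(c) The map is $R$-linear, since $z-a$ is invertible on both sides for $a\in F$. For an affinoid $X\subset U$ it extends to a bounded map $V_\tau(\Omega_m)\to V_{\tau'}(X)$ for large $m$. This extension is $\OO(\Omega_m)$-linear by the density of $R$. The resulting maps $V_\tau(X)\to V_{\tau'}(X)$ glue, and they commute with $\partial$.
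\end{proof}

The following is the only deep result we use.

\begin{thm}[Colmez--Dospinescu--Nizio\l{} {\cite[Thm.~0.4]{CDN20}}]\label{cdn}
The space $H^1_{\dR}(\Omega,V_\rho)$ is a Fr\'echet space. As a representation of $G$ it is isomorphic to $\sigma^*\otimes K^2$, where $\sigma^*$ is the full linear dual of an absolutely irreducible smooth supercuspidal representation $\sigma$.
\end{thm}

Up to normalization, $\sigma$ is the Jacquet--Langlands transfer of $\rho$. The theorem is stated in \cite{CDN20} after an unramified twist and an extension of scalars, both of which are harmless here. That the differential has closed image is a general property of smooth Stein spaces \cite{GK04}. If $\tau\subset\rho$ is $\Delta$-stable then $V_\tau$ is a direct summand of $V_\rho$, and we obtain two consequences.
\begin{itemize}
\item[(dR1)] The map $\partial:V_\tau(\Omega)\to V_\tau(\Omega)$ is a closed embedding.
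\item[(dR2)] The space $\pi$ of continuous linear forms on $V_\tau(\Omega)_{-2}$ which vanish on the image of $\partial$ is a smooth admissible representation of $\SL_2(F)$.
\end{itemize}

\section{Supports and finite generation}\label{supp}

In this section $V=V_\tau$ with $\tau\subset\rho$, and $M=V(\Omega)$. Operators act on the continuous dual $M'$ from the right, so that $\lambda e$ and $\lambda z$ mean $\lambda\circ e$ and $\lambda\circ z$. Our aim is to show that linear forms with a given radius of analyticity are supported on a fixed affinoid.

For a standard affinoid $X$ the space $M$ is dense in $V(X)$. Thus the Banach space $M'(X)=V(X)'$ is a subspace of $M'$. We have $M'=\bigcup_mM'(\Omega_m)$, and $M'(X)g=M'(g^{-1}X)$ for $g\in\SL_2(F)$, in any weight. If two standard affinoids meet, their union and intersection are standard. Tate's acyclicity theorem and Hahn--Banach then give an exact sequence of Banach spaces
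\begin{equation}\label{mv}
0\to M'(X_1\cap X_2)\to M'(X_1)\oplus M'(X_2)\to M'(X_1\cup X_2)\to0.
\end{equation}
Let $U$ be a finite union of open discs meeting $\PP^1(F)$. We call $\lambda$ \emph{regular on $U$} if $\lambda\in M'(X)$ for a standard $X$ disjoint from $U$, or equivalently if $\lambda\in M'(\Omega_m\smallsetminus U)$ for large $m$. Such forms make up a subspace of $M'$.

Put $r=|\varpi|^{-1/2}$ and
$$
X_m^+=\Omega_m\cap\{|z|\leq r\},\qquad X_m^-=\Omega_m\cap\{|z|\geq r\},\qquad U_m=\bigcup_{a\in\OO_F}\{|z-a|<|\varpi|^m\}.
$$
The intersection of $X_m^+$ and $X_m^-$ is the circle $A=\{|z|=r\}$. All three affinoids are standard, and they are stable under $n_b$ for $b\in\OO_F$.

\begin{lem}\label{horiz}
There is an integer $j\geq1$ with the following property. Let $m\geq j$ and $\mu\in M'(X_m^+)$. If $\mu e$ and all the $\mu(n_b-1)$ with $b\in\OO_F$ lie in $M'(A)$, then $\mu\in M'(X_j^+)$.
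\end{lem}

\begin{proof}
By (dR1) there are $j$ and $C$ such that $\|x\|_A\leq C\|ex\|_{\Omega_j}$ for all $x\in M$. By Hahn--Banach there is then a $\mu'\in M'(\Omega_j)$ with $\mu'e=\mu e$. So $\mu-\mu'$ lies in $\pi$. It is a smooth vector by (dR2), and we let $v$ be its average over the group $\{n_b:b\in\OO_F\}$. This is a finite average, so the hypothesis on $\mu$ gives
$$
v-\mu\in M'(\Omega_j).
$$
It suffices to show that $v$ is regular on $U_j$. For then so is $\mu$, and (\ref{mv}) gives $\mu\in M'(X_j^+)$.

Let $H_s\subset H$ be a principal congruence subgroup, of level $\varpi^s$, which fixes $v$. For $2i\geq s$ consider
$$
u=\sum_{b\in\varpi^{s-2i}\OO_F/\OO_F}vn_b.
$$
The group $t^{-i}H_st^i$ has an Iwahori factorization whose lower triangular part fixes $v$, and whose upper unipotent part is $\{n_b:b\in\varpi^{s-2i}\OO_F\}$. Hence $u$ is a multiple of the average of $v$ over this group, and so $ut^{-i}\in\pi^{H_s}$.

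The space $\pi^{H_s}$ is finite-dimensional, so it lies in $M'(\Omega_l)$ for some $l$ independent of $i$. Thus $u\in M'(t^{-i}\Omega_l)$. For large $i$ the affinoid $t^{-i}\Omega_l$ misses the disc $\{|z|\leq r\}$, so $u$ is regular on $U_j$.

Now let $b\in F\smallsetminus\OO_F$. The translate of $X_m^+$ by $-b$ misses $U_j$. So does the translate of $\Omega_j$, by (\ref{dist}). Therefore $vn_b$ is regular on $U_j$. Subtracting these terms from $u$ shows that $v$ is regular on $U_j$.
\end{proof}

We fix this $j$, and pass from horizontal forms to analytic ones by Taylor expansion.

\begin{lem}\label{taylor}
Let $\lambda\in M'(\Omega_m)$ and put $\lambda_i=\lambda e^i/i!$. Suppose that $\|\lambda_i\|_{\Omega_m}r^i\to0$, and that $\lambda n_b=\sum_ib^i\lambda_i$ for all $b\in\OO_F$. Then $\lambda$ is regular on $U_j$.
\end{lem}

\begin{proof}
We may assume $m\geq j$. Put $\beta_l=\sup_{i\geq l}\|\lambda_i\|r^i$, so that $\beta_l\to0$. The letter $C$ denotes constants independent of the indices and of $b$. By (\ref{mv}) we can write $\lambda_i=\mu_i+\nu_i$ with $\mu_i\in M'(X_m^+)$ and $\nu_i\in M'(X_m^-)$, both of norm at most $C\beta_ir^{-i}$. For $b\in\OO_F$ consider
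$$
\varepsilon_i=\mu_ie-(i+1)\mu_{i+1},\qquad\varepsilon_{i,b}=\mu_in_b-\sum_{q\geq0}\binom{i+q}{i}b^q\mu_{i+q}.
$$
The same expressions in the $\lambda_i$ vanish. So these forms lie in both $M'(X_m^+)$ and $M'(X_m^-)$. By (\ref{mv}) they lie in $M'(A)$, with norm at most $C\beta_ir^{-i}$.

Since $|z|\leq r$ on $X_m^+$, the series
$$
\kappa_l=\sum_{i\geq0}(-1)^i\binom{i+l}{l}\mu_{i+l}z^i
$$
converges in $M'(X_m^+)$. The binomial theorem gives $\mu_0=\sum_l\kappa_lz^l$. Now use the operator identities $z^ie=ez^i+iz^{i-1}$ and $z^in_b=n_b(z+b)^i$. The main terms cancel, by telescoping in the first case and by the binomial theorem in the second, and we are left with
$$
\kappa_le=\sum_i(-1)^i\binom{i+l}{l}\varepsilon_{i+l}z^i,\qquad
\kappa_l(n_b-1)=\sum_i(-1)^i\binom{i+l}{l}\varepsilon_{i+l,b}(z+b)^i.
$$
Both series converge in $M'(A)$.

Let $E$ be the Banach space of all $\mu\in M'(X_m^+)$ for which
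$$
\max\Big\{\|\mu\|_{X_m^+},\ \|\mu e\|_A,\ \sup_{b\in\OO_F}\|\mu(n_b-1)\|_A\Big\}
$$
is defined and finite. We have shown that $\kappa_l\in E$, with norm at most $C\beta_lr^{-l}$. By Lemma \ref{horiz} we have $E\subset M'(X_j^+)$, and the inclusion is bounded by the closed graph theorem. Hence $\sum_l\kappa_lz^l$ converges in $M'(X_j^+)$. So $\mu_0$ is regular on $U_j$, and so is $\lambda=\mu_0+\nu_0$.
\end{proof}

\begin{prop}\label{ft}
The $\g$-module $V(\Omega)_k$ is of finite type for all $k\geq-1$.
\end{prop}

\begin{proof}
We begin with $k=0$. Define $c$ by $|\varpi|^c=|p|^2$. For $g\in H$ and $b\in\varpi^{n+c}\OO_F$ the series $\exp(b\Ad(g)e)$ converges in $\UU_n$. Let $M_{n,m}$ be the quotient of $\UU_n\widehat{\otimes}_KV(\Omega_m)$ by the closed submodule generated by
$$
\xi\otimes x-1\otimes\xi x\qquad\text{and}\qquad\exp(b\Ad(g)e)\otimes x-1\otimes gn_bg^{-1}x,
$$
for all $\xi\in\g$, all $x$, and all such $g$ and $b$. The map $M\to M_{n,m}$ is $\g$-linear with dense image.

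Fix $m'$. For large $n$ the space $V(\Omega_{m'})$ is a Banach $\UU_n$-module in which the above relations hold. So for $m\geq m'$ there is a continuous map $M_{n,m}\to V(\Omega_{m'})$, and the norm of $M_{n,m}$ dominates $\|\cdot\|_{\Omega_{m'}}$. It remains to show that for fixed $n$ the module $M_{n,m}$ is finitely generated when $m$ is large.

Choose $s$ with $2s>n+c$, and let $m\geq2s+j$. Let $\Lambda$ be a continuous linear form on $M_{n,m+1}$, and put $\lambda=\Lambda(1\otimes-)\in M'(\Omega_{m+1})$. For $g\in H$ and $\xi=\Ad(g)e$ we have
$$
\|\lambda\xi^i\|\leq\|\Lambda\|\,|\varpi|^{-ni},\qquad\lambda gn_bg^{-1}=\sum_i\frac{b^i}{i!}\lambda\xi^i\quad(b\in\varpi^{n+c}\OO_F).
$$
Since $\Ad(t^s)e=\varpi^{2s}e$, the form $\lambda gt^s$ satisfies the hypotheses of Lemma \ref{taylor} on some $\Omega_{m''}$. So $\lambda$ is regular on $gt^sU_j$, which contains the hole of $\Omega_m$ around $g\cdot0$. As $g$ varies we obtain every hole, and (\ref{mv}) gives $\lambda\in M'(\Omega_m)$.

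By the closed graph theorem, $\|\lambda\|_{\Omega_m}\leq C\|\Lambda\|$ with $C$ independent of $\Lambda$. Applying this to $\Lambda u$ for $u\in\UU_n$ shows that $\Lambda$ extends to $\UU_n\widehat{\otimes}V(\Omega_m)$. The extension kills the relations, by density. Thus the map $M_{n,m+1}\to M_{n,m}$ is surjective on duals, so it is a closed embedding. It has dense image, so it is bijective. In particular the natural map
$$
\phi:\UU_n\widehat{\otimes}_KV(\Omega_{m+1})\longrightarrow M_{n,m}
$$
is surjective.

The restriction $V(\Omega_{m+1})\to V(\Omega_m)$ is a limit of maps of finite rank, because $\Omega_m$ is relatively compact in $\Omega_{m+1}$. So $\phi$ is a limit of $\UU_n$-linear maps whose images lie in finitely generated submodules. A small perturbation of a surjection of Banach spaces is surjective. Hence $M_{n,m}$ is finitely generated.

For $k\geq0$ multiplication makes $V(\Omega)_k$ a quotient of $V(\Omega)_0\otimes P_k$. For $k=1$ the kernel is $V(\Omega)_{-1}$. Now apply Lemma \ref{stable}.
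\end{proof}

\section{Verma modules and slopes}\label{verma}

Fix $k\geq-1$.

\begin{defn}
Let $a\in\PP^1(F)$, and write $a=g\cdot0$ with $g\in H$. A vector $x$ in a $\g$-module is \emph{primitive at $a$} if
$$
(\Ad(g)f)x=0\qquad\text{and}\qquad(\Ad(g)h)x=(k+2)x.
$$
\end{defn}

This does not depend on $g$, since the stabilizer of $0$ is lower triangular. Let $\VV_n$ be the Banach space with orthonormal basis $v_0,v_1,\ldots$, made into a $\UU_n$-module by
$$
\varpi^nev_i=v_{i+1},\qquad hv_i=(k+2+2i)v_i,\qquad fv_i=-\varpi^ni(k+1+i)v_{i-1}.
$$
This is the completed Verma module generated by the vector $v_0$, which is primitive at $0$. If $x$ is primitive at $0$ in a Banach $\UU_n$-module, then $v_i\mapsto(\varpi^ne)^ix$ defines a continuous surjection $\VV_n\to\UU_nx$. For other points $a$ the same holds after twisting by $\Ad(g)$.

The next lemma is the slope argument of \cite[Sect.~6]{LS22}, in the form we need.

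\begin{lem}\label{simple}
The $\UU_n$-module $\VV_n$ is simple.
\end{lem}

\begin{proof}
Let $W$ be a nonzero submodule. It is closed. Since $i(k+1+i)\neq0$ for $i\geq1$, applying a power of $f$ to a nonzero element gives some $x=\sum_ic_iv_i\in W$ with $c_0\neq0$. Let $x^{\geq s}$ be the sum of the terms for which $p^s$ divides $i$.

The operator $N=(h-k-2)/2$ multiplies $v_i$ by $i$. Consequently
$$
x^{\geq s}-x^{\geq s+1}=\lim_{l\to\infty}\big(p^{-s}N\big)^{(p-1)l!}\,x^{\geq s}.
$$
By induction on $s$, all the $x^{\geq s}$ lie in $W$. They converge to $c_0v_0$ as $s\to\infty$, because $c_i\to0$. So $W$ contains the generator $v_0$.
\end{proof}

We realize these modules in spaces of functions. Let $\NN_m=\OO(\Omega_m)/P_k$, with the weight $k$ actions of $\g$ and $H$. Restriction gives injections $\NN_{m+1}\hookrightarrow\NN_m$, and the intersection of all the $\NN_m$ is $\OO(\Omega)/P_k$. For $a=g\cdot0$ let $\delta_a$ be the class of $g\cdot z^{-1}$. It is well defined up to a nonzero scalar.

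\begin{lem}\label{delta}
The vectors of $\NN_m$ which are primitive at $a$ are the multiples of $\delta_a$. For $n\geq m$ the vectors $(\varpi^n\Ad(g)e)^i\delta_a$ are bounded in $\NN_m$ as $i$ varies.
\end{lem}

\begin{proof}
Since $H$ preserves $\Omega_m$, we may take $g=1$. By (\ref{lie}) we have $hz^{-1}=(k+2)z^{-1}$ and $fz^{-1}=-(k+1)\in P_k$, so $\delta_0$ is primitive.

Conversely, suppose the class of $\varphi\in\OO(\Omega_m)$ is primitive at $0$. The condition on $h$ says that $(z\partial+1)\varphi\in P_k$. The operator $z\partial+1$ is bijective on $P_k$, so after changing $\varphi$ by an element of $P_k$ we have $\partial(z\varphi)=0$. Then $\varphi$ is a multiple of $z^{-1}$.

Finally $(\varpi^ne)^iz^{-1}=\varpi^{ni}\,i!\,z^{-i-1}$, which has norm at most $|\varpi|^{-m}$ by (\ref{dist}).
\end{proof}

\begin{prop}\label{tobdry}
Let $Q\neq0$ be a $\g$-module of finite type. Suppose that its primitive vectors, taken at all points of $\PP^1(F)$, generate a dense submodule. Then there is a nonzero continuous $\g$-linear map $Q\to\OO(\Omega)/P_k$.
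\end{prop}

\begin{proof}
Let $Q\to Q_n$ be any map as in the definition of finite type. The primitive vectors generate a dense $\UU_n$-submodule of $Q_n$, and submodules are closed. So $Q_n$ is generated by finitely many primitive vectors.

Choose such a map with $Q_n\neq0$, and a simple quotient $S$ of $Q_n$. Then $S$ is generated by a vector which is primitive at some point $a=g\cdot 0$. By Lemma \ref{simple}, $S$ is isomorphic to the twist of $\VV_n$ by $\Ad(g)$. Lemma \ref{delta} gives a continuous $\g$-linear map $S\to\NN_n$ sending the generator to $\delta_a$. Since $Q$ has dense image in $S$, we obtain a nonzero continuous $\g$-linear map
$$
T:Q\longrightarrow\NN_n.
$$

We claim that $T(Q)\subset\NN_m$ for every $m\geq n$. By finite type, $T$ factors through a continuous $\g$-linear map $T':Q_{n'}\to\NN_n$ for some $n'\geq m$. Every element of $Q_{n'}$ is a finite sum of elements
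$$
y=\sum_ic_i\big(\varpi^{n'}\Ad(g)e\big)^ix,\qquad c_i\to0,
$$
with $x$ primitive at $g\cdot0$ for some $g\in H$. By Lemma \ref{delta} the vector $T'(x)$ is a multiple of $\delta_{g\cdot0}$, and the series for $T'(y)$ converges in $\NN_m$. This proves the claim.

So $T$ takes values in $\OO(\Omega)/P_k$. It is continuous for the Fr\'echet topology by the closed graph theorem.
\end{proof}

\section{The Cauchy transform}\label{cauchy}

We now show that the map produced by Proposition \ref{tobdry} cannot exist on a nontrivial connection.

\begin{prop}\label{nomap}
Suppose $\tau^\Delta=0$, and let $M=V_\tau(\Omega)$ and $k\geq-1$. Every continuous linear map $T:M\to\OO(\Omega)/P_k$ which commutes with $\partial$ and $z\partial$ is zero.
\end{prop}

\begin{proof}
First let $k=-1$, so that $T$ takes values in $\OO(\Omega)$. The identity $\partial z=z\partial+1$ shows that $T(zx)-zT(x)$ is killed by $\partial$. Hence
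$$
T(zx)=zT(x)+\lambda(x)
$$
for a continuous linear form $\lambda$ on $M$. Since $T$ commutes with $\partial$ and $z\partial$, we have $\lambda(\partial x)=0$. The form $\lambda$ extends to $V_\tau(\Omega_m)$ for some $m$.

Choose $s$ with $2s>m$. Cover $\PP^1(F)$ by finitely many disjoint closed discs $B$, namely $B_\infty=\{|z|\geq|\varpi|^{-2s}\}$ and the discs $\{|z-a|\leq|\varpi|^{2s}\}$ with $a\in F\smallsetminus B_\infty$. Each is an $\SL_2(F)$-translate of the closed unit disc. For $x\in M$ and $\zeta\in B$ put
$$
C(x)(\zeta)=\lambda\Big(\frac{x}{z-\zeta}\Big).
$$
By (\ref{dist}) the geometric series for $(z-\zeta)^{-1}$ converges uniformly for $z\in\Omega_m$ and $\zeta\in B$. So $C$ is a continuous map $M\to\OO(B)$, and on $B_\infty$ the function $C(x)$ vanishes at $\infty$. From the definition and from $\lambda\circ\partial=0$ we get
$$
C(zx)(\zeta)=\zeta\,C(x)(\zeta)+\lambda(x),\qquad C(\partial x)(\zeta)=\lambda\Big(\frac{x}{(z-\zeta)^2}\Big)=\frac{d}{d\zeta}C(x)(\zeta).
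$$

Therefore $T-C:M\to\OO(B\cap\Omega)$ commutes with $z$ and $\partial$. By Lemma \ref{conn}(c) it is given by a horizontal section of $V_{\tau^\vee}$ on $B\cap\Omega$. By Lemma \ref{conn}(b) it is zero. Thus $T(x)$ agrees with $C(x)$ on each $B\cap\Omega$. The discs $B$ and the affinoid $\Omega_{m'}$ cover $\PP^1$ when $m'$ is large, so $T(x)$ extends to a function on $\PP^1$. This function vanishes at $\infty$, and so $T(x)=0$.

Now let $k\geq0$, and argue by induction. Let $\varphi\in\OO(\Omega)$ represent $T(x)$. The class $T(zx)-z\varphi$ is killed by $\partial$ in $\OO(\Omega)/P_k$, so it is a multiple of $z^{k+1}$. Changing $\varphi$ by a multiple of $z^k$, we can make it zero. Hence there is a unique lift $T_1(x)\in\OO(\Omega)/P_{k-1}$ of $T(x)$ such that
$$
zT_1(x)=T(zx)\quad\text{in }\OO(\Omega)/P_k.
$$
The map $T_1$ is linear, and it is continuous by the closed graph theorem.

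The class $\partial T_1(x)$ lifts $T(\partial x)$, and $z\cdot\partial T_1(x)=T(z\cdot\partial x)$. So $\partial T_1(x)=T_1(\partial x)$ by uniqueness. Similarly $z\partial T_1(x)$ lifts $T(z\partial x)$, and
$$
z\cdot z\partial T_1(x)=(z\partial-1)\big(zT_1(x)\big)=(z\partial-1)T(zx)=T(z\cdot z\partial x).
$$
So $T_1$ also commutes with $z\partial$. By induction $T_1=0$, and hence $T=0$.
\end{proof}

\section{Irreducibility}

We can now put the three steps together.

\begin{prop}\label{generate}
Let $\tau\subset\rho$ be $\Delta$-stable, let $k\geq-1$, and put $M=V_\tau(\Omega)_k$. If a closed $\g$-submodule $W\subset M$ generates the sheaf $V_\tau$, then $W=M$.
\end{prop}

\begin{proof}
Put $Q=M/W$. It is of finite type by Proposition \ref{ft} and Lemma \ref{stable}. We show that its primitive vectors generate a dense submodule.

By (\ref{lie}) the space $W$ is stable under $\partial$ and $z\partial$. For $w\in W$ we compute
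$$
f(z^{-1}w)=z\partial w-(k+1)w,\qquad h(z^{-1}w)=(k+2)z^{-1}w-2\partial w.
$$
So the image of $z^{-1}w$ in $Q$ is primitive at $0$. Moreover
$$
e(z^{-i}w)=iz^{-i-1}w+z^{-i}ew.
$$
By induction on $i$, the image of every $z^{-i}W$ lies in the submodule generated by the image of $z^{-1}W$.

For $g\in H$ apply this to the closed $\g$-submodule $g^{-1}W$, and translate by $g$. With $y_g=z\circ g^{-1}$, we find that the image of every $y_g^{-i}W$ lies in the submodule of $Q$ generated by vectors which are primitive at $g\cdot0$. The function $y_g^{-1}$ has a simple pole at $g\cdot0$ and no other pole. By partial fractions, $R$ is spanned by the functions $y_g^{-i}$ with $g\in H$ and $i\geq0$. Hence the primitive vectors generate a submodule containing the image of $RW$.

Finally $RW$ is dense in $M$. Indeed $W$ generates $V_\tau(\Omega_m)$ over $\OO(\Omega_m)$ for every $m$, and $R$ is dense in $\OO(\Omega_m)$.

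If $Q\neq0$, Proposition \ref{tobdry} now gives a nonzero continuous $\g$-linear map $M\to Q\to\OO(\Omega)/P_k$. It commutes with $\partial$ and $z\partial$, which contradicts Proposition \ref{nomap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (a) and (b)]
Let $W\subset\OO_k(\rho)$ be closed and $\g$-stable. The subsheaf of $V_\rho$ generated by $W$ is coherent, because the rings $\OO(\Omega_m)$ are Noetherian. It is also stable under $\partial$. By Lemma \ref{conn}(a) it equals $V_\tau$ for some $\Delta$-stable $\tau\subset\rho$. Proposition \ref{generate} gives $W=V_\tau(\Omega)$.

Conversely, each $V_\tau(\Omega)$ is closed and stable under $\SL_2(F)$. We saw in Section \ref{cover} that a closed subspace stable under an open subgroup of $\SL_2(F)$ is $\g$-stable. This proves (a).

If $W$ is stable under $G$, then (\ref{perm}) shows that $\tau$ is stable under $D^\times$. So $\tau$ is $0$ or $\rho$, which proves (b).
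\end{proof}

\section{Multiplicity one}

It remains to see that the irreducible modules we have found are pairwise distinct. Choose the level $\ell$ deep enough for both $\rho$ and $\rho'$.

\begin{proof}[Proof of Theorem \ref{main}, part (c)]
Let $T:\OO_k(\rho)\to\OO_k(\rho')$ be continuous and $\g$-linear. As in Section \ref{cauchy}, the section $T(zx)-zT(x)$ is horizontal. The bundle $V_{\rho'}$ has no nonzero horizontal sections, so $T$ commutes with $z$. By Lemma \ref{conn}(c), $T$ is a horizontal section of $V_{\Hom(\rho,\rho')}$. By Lemma \ref{conn}(a) it comes from a unique element of $\Hom_{D^1}(\rho,\rho')$, and every such element defines a continuous $\g$-linear map. By (\ref{perm}) this map commutes with $G$ exactly when the element commutes with $D^\times$.
\end{proof}

In particular, non-isomorphic irreducible constituents $\tau$ of $\rho|_{D^1}$ give topologically simple $\g$-modules $V_\tau(\Omega)_k$ which are not isomorphic to each other.

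\section{The example of differential forms}\label{forms}

We close with the weight $k=-2$, where irreducibility fails in a way that can be described completely. Put $\Omega^1(\rho)=(H^0(\MM,\Omega^1)\otimes\rho)^{D^\times}$. By Theorem \ref{cdn} there is an exact sequence of Fr\'echet representations of $G$,
$$
0\longrightarrow\OO_0(\rho)\overset{d}{\longrightarrow}\Omega^1(\rho)\longrightarrow\sigma^*\otimes K^2\longrightarrow0.
$$
For a subspace $L\subset K^2$ let $W_L$ be the preimage of $\sigma^*\otimes L$.

\begin{prop}
The nonzero closed $G$-stable subspaces of $\Omega^1(\rho)$ are exactly the $W_L$. In particular $\Omega^1(\rho)$ has length three. For each line $L$ the representation $W_L$ is a non-split extension of two topologically irreducible representations.
\end{prop}

\begin{proof}
Let $W$ be nonzero, closed and $G$-stable, and pick a nonzero form $x\,dz\in W$. Then $e(x\,dz)=-dx$ lies in $W$. It is nonzero, because $V_\rho$ has no nonzero horizontal sections. So $W$ meets $d\OO_0(\rho)$, and it contains $d\OO_0(\rho)$ by Theorem \ref{main}(b).

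The quotient $W/d\OO_0(\rho)$ is the annihilator of a subrepresentation of $\sigma\oplus\sigma$. Since $\sigma$ is absolutely irreducible and admissible, this annihilator is $\sigma^*\otimes L$ for some $L$. The extensions do not split, because every nonzero closed subrepresentation contains $d\OO_0(\rho)$.
\end{proof}

When $F=\Q_p$, the duals of the $W_L$ for lines $L$ are the representations of Breuil and Strauch. By \cite{DLB17} they are the locally analytic vectors in the Banach representations given by the $p$-adic Langlands correspondence. The proposition shows that their analogues have length two over every $p$-adic field.

\end{document}
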